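# Dimers with bulk disorder: breakdown of the Pokrovsky–Talapov law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the dimer model on the square grid with i.i.d. edge weights. Without disorder, the free energy departs from its frozen value as the power $3/2$ of the distance from the frozen phase. This Pokrovsky–Talapov law is known to survive weak interactions and layered disorder. We prove that it does not survive bulk disorder, however weak. For every non-deterministic weight distribution with compact support in $(0,\infty)$, and at every point of the frozen boundary, the singular part of the free energy is $o({\rm distance}^{3/2})$. For almost every direction of the normal to the boundary, the critical exponent is at least $8/5$. It never exceeds $3$, so the transition remains of finite order. A change of exponent was predicted by Kardar and Nelson in 1985. The proof does not use exact solvability.

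*Key words and phrases.* Dimer model; quenched disorder; disorder relevance; Pokrovsky–Talapov law; smoothing inequality; directed polymer.

## 1 Introduction

According to the Harris criterion [Ha], arbitrarily weak quenched randomness should change the critical exponents of any transition at which the specific heat of the homogeneous system diverges as a power. Theorems of this kind are scarce. First-order transitions are rounded in two dimensions [AW], suitably defined correlation lengths obey a general lower bound [CCFS], and the depinning transition, whose disorder lives on a line, becomes at least of second order [GT]. Much less is known for continuous transitions of lattice models with independent disorder in the bulk.

The dimer model has a transition to which the criterion applies. At distance $\varepsilon$ from a frozen phase, the singular part of its free energy is of order $\varepsilon^{3/2}$. This is the Pokrovsky–Talapov law [PT], and it is remarkably stable. It holds for periodic weights [KOS, ADPZ] and for weakly interacting dimers [GMRT]. Moulard and Toninelli [MT] showed that it also holds at the frozen boundary when the weights are random and constant along rows, although such disorder has strong effects elsewhere in the phase diagram. They asked whether i.i.d. weights lead to the same thermodynamics.

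Physicists expect that they do not. Close to a frozen phase, a dimer configuration is a dilute gas of non-intersecting lines. Lines at distance $\ell$ from each other lose a free energy of order $\ell^{-2}$ per unit length, which gives the exponent $3/2$. Kardar and Nelson [KN] argued that in a random medium the loss is of order $\ell^{-1}$, which gives the exponent $2$. This is supported by the replica Bethe ansatz [Ka]; see [BETZ] for numerical tests on dimers. On the rigorous side, Duits and Van Peski [DV] found an exactly solvable family of independent Gamma weights on the Aztec diamond and proved that disorder changes the fluctuation exponent of turning points. We are not aware of any result on the critical exponent for general weights.

In this work we prove that bulk disorder is relevant at this transition. The Pokrovsky–Talapov law fails at every point of the frozen boundary and for every disorder strength (Theorem 1.2). The exponent is strictly larger than $3/2$ outside a set of normal directions of Hausdorff dimension zero, and it is at least $8/5$ for almost every direction (Theorem 1.3). It is always finite (Theorem 1.4). In particular, the question of [MT] has a negative answer.

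The main step is a smoothing inequality, Proposition 4.2, which bounds the free energy of the gas of lines in terms of a single line. It rests on a dichotomy.

- If the free energy of one line fluctuates strongly, then a given region is unfavourable to all lines with positive probability. By the van den Berg–Kesten (BK) inequality, it is then exponentially unlikely to carry many disjoint favourable lines.
- If it fluctuates weakly, we tilt the law of the disorder, in the spirit of [GT]. All the lines profit from the tilt, while its entropic cost is paid only once.

The BK inequality is a standard tool for disjoint paths at zero temperature, see e.g. [BGHH]. At positive temperature entropy is an obstacle, which was overcome for integrable polymers in [GHZ]. We get around it with the Gumbel perturbation bound of Hazan and Jaakkola [HJ].

To treat every boundary point, we also need the shape function of one line to be differentiable. Such a result was recently obtained for planar last-passage percolation in [JRS], following the work [OA] on first-passage percolation. Our polymer is a different model, so Section 5 gives a self-contained proof of this auxiliary fact.

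We do not prove the predicted value $2$. Our inequality would give the upper bound $\varepsilon^2$ if the KPZ exponents of a single line were available (Remark 4.3). The nature of the phase far from the frozen boundary also remains open.

### 1.1 The model and the free energy

Let $\mathbb T_N=(\mathbb Z/2N\mathbb Z)^2$. A vertex $(x,y)$ is black if $x+y$ is odd, and white otherwise. The edges carry i.i.d. positive weights $w(e)$.

**Assumption 1.** The law of $w(e)$ is compactly supported in $(0,\infty)$ and is not a Dirac mass. We normalize it by $\mathbb E\log w(e)=0$, which only shifts the free energy by a constant.

We introduce magnetic fields $H_1,H_2$ as in [MT]. The weight of a vertical edge is multiplied by $e^{H_1}$ if its lower endpoint is black, and by $e^{-H_1}$ otherwise. The weight of a horizontal edge is multiplied by $e^{H_2}$ if its left endpoint is white, and by $e^{-H_2}$ otherwise. Let $Z_N$ be the sum, over the perfect matchings of $\mathbb T_N$, of the product of these weights, and set
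$$F(H_1,H_2)=\limsup_{N\to\infty}\frac1{4N^2}\,\mathbb E\log Z_N .$$
We will not need the existence of the limit, since our lower bounds hold for the $\liminf$. By Azuma's inequality, removing the expectation almost surely does not change either quantity.

Let $D_0$ be the matching formed by the vertical edges whose lower endpoint is black. Its contribution shows that
$$f(H_1,H_2):=F(H_1,H_2)-H_1/2\ \ge\ 0 .$$
The *frozen phase* is the set $\{f=0\}$. The three other frozen phases are its images under lattice symmetries. When $w\equiv1$, it is the set $\{H_1\ge \mathbf H_c\}$ with $\sinh \mathbf H_c=\cosh H_2$, and
$$f(\mathbf H_c-\varepsilon,H_2)\sim r(H_2)\,\varepsilon^{3/2},\qquad r(H_2)>0. \tag{1.1}$$
With disorder, the frozen phase is described by the shape function $g$ of a directed polymer, defined in Section 2.

**Proposition 1.1.** *There is a continuous concave function $g$ on $[-1,1]$ such that $f(H_1,H_2)=0$ if and only if*
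$$H_1\ge H_c(H_2):=\max_{v\in[-1,1]}\,[g(v)+H_2v].$$
*The function $g$ is continuously differentiable on $(-1,1)$, and $g'$ maps this interval onto $\mathbb R$.*

Thus the boundary of the frozen phase is parametrized continuously by $v\in(-1,1)$. The point with $H_2=-g'(v)$ has outer normal $(-1,v)$.

### 1.2 Smoothing of the transition

Assumption 1 is in force throughout. For fixed $H_2$, write
$$\varphi(\varepsilon)=f(H_c(H_2)-\varepsilon,H_2).$$
Our main result is that (1.1) fails everywhere.

**Theorem 1.2.** *For every $H_2\in\mathbb R$,*
$$\lim_{\varepsilon\searrow0}\ \varepsilon^{-3/2}\varphi(\varepsilon)=0 .$$

At almost all points the gain is a power of $\varepsilon$.

**Theorem 1.3.** *Let $v\in(-1,1)$ and $H_2=-g'(v)$. Suppose that, for some $\alpha\in(0,1]$,*
$$g(v+u)-g(v)-g'(v)u=O(|u|^{1+\alpha})\quad\text{as }u\to0. \tag{1.2}$$
*Then, for small $\varepsilon$,*
$$\varphi(\varepsilon)\le C\,\varepsilon^{\frac32+\frac{\alpha}{4+6\alpha}}\sqrt{\log(1/\varepsilon)} .$$
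*Condition (1.2) holds with some $\alpha>0$ for all $v$ outside a set of Hausdorff dimension zero. It holds with $\alpha=1$ for Lebesgue-almost every $v$, and then*
$$\varphi(\varepsilon)\le C\,\varepsilon^{8/5}\sqrt{\log(1/\varepsilon)} .$$

In particular, the last bound holds on a dense set of boundary points. In the other direction, there is no essential singularity.

**Theorem 1.4.** *For every $H_2$ and small $\varepsilon$, we have $\varphi(\varepsilon)\ge c\,\varepsilon^3/\log(1/\varepsilon)$. For Lebesgue-almost every $H_2$, we have $\varphi(\varepsilon)\ge c\,\varepsilon^{5/2}/\log(1/\varepsilon)$.*

**Remark 1.5.** By convexity, the density of lines $\varphi'(\varepsilon)$ is at most $\varphi(2\varepsilon)/\varepsilon$. It is therefore $o(\sqrt\varepsilon)$ everywhere, and at most $\varepsilon^{3/5-o(1)}$ for almost every $v$. Without disorder it is of order $\sqrt\varepsilon$.

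**Remark 1.6.** Deleting the vertical edges that are not in $D_0$ produces the hexagonal lattice. The results and proofs remain valid in that case, with the odd sites introduced below removed.

Below, $c$ and $C$ denote positive constants that depend only on the law of $w$ and on $H_2$, unless indicated otherwise.

## 2 Lines and the directed polymer

### 2.1 The line representation

We regard the vertical coordinate as a time $t$. White vertices are called *even sites* and black vertices *odd sites*. The allowed *steps* and their weights are the following.

- From an even site $(x,t)$ to $(x\pm1,t+1)$, with weight $w(e)/w(e')$. Here $e=\{(x,t),(x\pm1,t)\}$ and $e'=\{(x\pm1,t),(x\pm1,t+1)\}\in D_0$.
- From an even site $(x,t)$ to $(x,t+1)$, with weight $w(e)$, where $e$ joins the two sites.
- From an odd site $(x,t)$ to $(x,t+1)$, with weight $1/w(e)$, where $e\in D_0$ joins the two sites.

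A *path* $\gamma$ is a succession of steps. It has a duration $t(\gamma)$, a horizontal displacement $x(\gamma)$, and a weight $W(\gamma)$ equal to the product of its step weights. For a set $\mathcal S$ of paths, let $W(\mathcal S)=\sum_{\gamma\in\mathcal S}W(\gamma)$. Paths are *disjoint* if they share no site.

Given a matching $D$, orient the edges of $D\setminus D_0$ from white to black and those of $D_0\setminus D$ upwards. We obtain oriented cycles. Recording the vertex at which a cycle enters each row turns it into a closed path. Two paths that use the same black vertex share the white site above it, so this is a bijection between matchings and families $\mathcal A$ of disjoint closed paths on $\mathbb T_N$. Hence
$$Z_N=e^{2N^2H_1}\prod_{e\in D_0}w(e)\ \sum_{\mathcal A}\prod_{\gamma\in\mathcal A}W(\gamma)\,e^{-H_1t(\gamma)+H_2x(\gamma)} . \tag{2.1}$$

Define *layer $t$* as the set of edges in row $t$ or between rows $t$ and $t+1$. We will use three properties.

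**(P1)** The logarithms of the step weights are bounded. Steps from time $t$ to time $t+1$ depend only on layer $t$. The law of the weights is invariant under translations by even sites.

**(P2)** A path visits the white endpoint of every edge it uses, so disjoint paths use disjoint sets of edges. Disjoint paths keep their horizontal order. A path of duration $t$ uses between $\lfloor t/2\rfloor$ and $t$ edges of $D_0$.

**(P3)** An odd site has exactly one predecessor and one successor, and both are even.

Except in (2.1) and Section 4, paths live on $\mathbb Z^2$. Let $\mathcal S$ be a deterministic non-empty set of paths between two rows at distance $t$. Changing one layer changes $\log W(\mathcal S)$ by at most $C$. So, by Azuma's inequality,
$$\mathbb E\exp\big(s[\log W(\mathcal S)-\mathbb E\log W(\mathcal S)]\big)\le e^{Cs^2t},\qquad s\in\mathbb R. \tag{2.2}$$

### 2.2 The shape function

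Let $G(z,z')$ be the logarithm of the total weight of the paths from $z$ to $z'$. On the cone $\mathcal C$ of even sites $(x,t)$ with $|x|\le t$, the function $\Gamma(z)=\mathbb EG(0,z)$ is superadditive. Therefore $\lim_k\Gamma(kz)/k=t\,g(x/t)$ for a concave function $g$ on $\mathbb Q\cap[-1,1]$. The rate of convergence below is obtained by Alexander's method [Al].

**Lemma 2.1.** *The function $g$ extends continuously to $[-1,1]$, and its slopes at $\pm1$ are infinite. For $(x,t)\in\mathcal C$ with $t\ge2$,*
$$t\,g(x/t)-C\sqrt{t\log t}\ \le\ \Gamma(x,t)\ \le\ t\,g(x/t). \tag{2.3}$$
*For arbitrary sites with $z'-z=(x,t)$, we have $\mathbb EG(z,z')\le t\,g(x/t)+C$.*

*Proof.* Let $\hat\Gamma_t$ be the concave hull of $\Gamma(\cdot,t)$ on $[-t,t]$. Superadditivity gives $\hat\Gamma_t(tv)\le t\,g(v)$. For arbitrary sites with $z'-z=(x,t)$, we have
$$\mathbb EG(z,z')\le\hat\Gamma_t(x)+C .$$
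To see this, remove the forced steps at odd endpoints and restore the duration $t$ by appending diagonal steps. If one step is missing, average over its two directions. If two are missing, append one in each direction.

Let $z=(x,n)\in\mathcal C$, and let $k$ be a multiple of $t$. Decompose the paths from $0$ to $kz$ according to their positions at the multiples of $t$. There are $m=kn/t$ blocks and at most $(2t+1)^m$ choices of positions. Take $s=\sqrt{\log t/t}\le 1$. By Jensen's inequality, the bound $(\sum a_i)^s\le\sum a_i^s$, (2.2) and the concavity of $\hat\Gamma_t$,
$$\Gamma(kz)\le\tfrac1s\log\mathbb E\,e^{sG(0,kz)}\le m\big[\hat\Gamma_t(tx/n)+C\sqrt{t\log t}\big].$$
Letting $k\to\infty$, we obtain
$$\hat\Gamma_t(tv)\le t\,g(v)\le\hat\Gamma_t(tv)+C\sqrt{t\log t}. \tag{2.4}$$
So $g$ is a uniform limit of continuous concave functions.

Let $E(n)$ be the maximum of $t\,g(x/t)-\Gamma(x,t)$ over the points of $\mathcal C$ with $t\le n$. Take $z=(x,n)\in\mathcal C$ with $n\ge8$, and put $t=\lfloor n/4\rfloor$. We can write $z=\alpha_1z_1+\alpha_2z_2$, with $\alpha_i\ge0$ and $z_i\in\mathcal C$ at time $t$, in such a way that
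$$\textstyle\sum_i\alpha_i\Gamma(z_i)=\frac nt\hat\Gamma_t(tx/n).$$
The remainder $z^*=z-\sum_i\lfloor\alpha_i\rfloor z_i$ belongs to $\mathcal C$ and has time coordinate at most $n/2$. By concavity of $g$,
$$\textstyle\Gamma(z^*)\ge\sum_i(\alpha_i-\lfloor\alpha_i\rfloor)\Gamma(z_i)-E(n/2).$$
Superadditivity and (2.4) now give $\Gamma(z)\ge n\,g(x/n)-C\sqrt{n\log n}-E(n/2)$. Iterating proves (2.3).

Finally, only one path joins $0$ to $(\pm t,t)$, so $g(\pm1)=0$. Keeping only diagonal steps, Jensen's inequality gives $\Gamma(x,t)\ge\log\binom{t}{(t+x)/2}$. Hence $g(v)$ is at least the entropy of a Bernoulli variable of parameter $(1+v)/2$, which has infinite slope at $v=\pm1$. ∎

From now on we write $\theta$ for $H_2$. We define $H_c(\theta)=\max_v[g(v)+\theta v]$, and
$$W_\theta(\gamma)=W(\gamma)\,e^{-H_c(\theta)t(\gamma)+\theta x(\gamma)},\qquad g_\theta(v)=g(v)+\theta v-H_c(\theta).$$
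Let $G_\theta$ be defined like $G$, with $W_\theta$ in place of $W$. We also allow sets of sites as its arguments. Note that $\max g_\theta=0$, and that the maximizers lie in $(-1,1)$.

### 2.3 Tilting the disorder

For $e\in D_0$, put $\omega_e=-\log w(e)$. For $\delta\in[0,1]$, let $\mathbb P_\delta$ be the product measure under which the law of each $\omega_e$ is tilted by $e^{\delta\omega_e}$. The other weights keep their law.

**Lemma 2.2.** *Let $e^\Phi$ be a non-zero polynomial in finitely many variables $e^{\omega_e}$, of degree at most one in each. Assume that its coefficients are non-negative and depend only on the other weights. Put $\pi_e=\partial\Phi/\partial\omega_e$. Then, uniformly in $\delta$,*
$${\rm Cov}_\delta(\omega_e,\Phi)\ge c\,\mathbb E_\delta\pi_e,\qquad {\rm Cov}_\delta(\omega_e,\Phi^+)\le C\,\mathbb E_\delta\pi_e .$$

*Proof.* Condition on all the weights except $\omega_e$. Then $\pi_e=be^{\omega_e}/(a+be^{\omega_e})$ with $a,b\ge0$. This changes by at most a bounded factor when $\omega_e$ varies in a bounded interval. Now write
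$${\rm Cov}_\delta(\omega_e,\Phi)=\tfrac12\mathbb E_\delta\big[(\omega_e-\omega_e')(\Phi(\omega_e)-\Phi(\omega_e'))\big],$$
with $\omega'_e$ an independent copy, and do the same for $\Phi^+$. The variance of $\omega_e$ is bounded away from $0$ and $\infty$, which concludes the proof. ∎

Recall that $\partial_\delta\mathbb E_\delta\Psi=\sum_e{\rm Cov}_\delta(\omega_e,\Psi)$. When $\Phi$ is the logarithm of a partition function, $\sum_e\pi_e$ is the mean number of edges of $D_0$ used.

## 3 Downward fluctuations of one line

A *window* is a set of at least two consecutive sites of one row. Its *width* is its cardinality. For a window $I$, let $X^I_t$ be the logarithm of the total $W_\theta$-weight of the paths of duration $t$ that start in $I$. Define $Y^z_t$ in the same way for a single starting site $z$, and let $Y=Y^0$. These processes have bounded increments. Stopping times refer to the filtration that reveals the layers in increasing order.

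There are also backward processes $\check X^I,\check Y^z$, defined through the paths that *end* in $I$ or at $z$. Every statement of this section has a backward version, with the same proof.

Lemma 2.1, (2.2) and a union bound give
$$\mathbb E\max_{s\le t}|Y_s|\le C\sqrt{t\log t},\qquad t\ge2. \tag{3.1}$$
We measure downward fluctuations by
$$S_L=\max_{0\le t\le L}(-Y_t),\qquad\Delta(L)=\mathbb ES_L,\qquad\bar\Delta(L)=\max(\Delta(L),\check\Delta(L)),$$
where $\check\Delta$ is the backward analogue of $\Delta$.

**Lemma 3.1.** *For every bounded stopping time $\tau$, we have $\mathbb EY_\tau\le C$. Moreover $\mathbb ES_L^2\le C(1+\Delta(L))^2$.*

*Proof.* Let $p_\tau$ be the polymer distribution of the endpoint at time $\tau$. By Jensen's inequality,
$$Y_{\tau+t}\ge Y_\tau+\sum_zp_\tau(z)\,Y^z_t . \tag{3.2}$$
Given the past, $Y^z$ is a copy of $Y$ if $z$ is even. If $z$ is odd, it is within $C$ of such a copy, by (P3).

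Put $a(n)=\mathbb EY_n$, which is $o(n)$ by (3.1). If $\tau\le k\le n$, then (3.2) gives
$$\mathbb EY_\tau\le C+\mathbb E[a(n)-a(n-\tau)].$$
Average over $n\in[k,n']$ and let $n'\to\infty$. The last term telescopes and tends to zero, which proves the first claim.

Next, apply (3.2) at the first time when $Y\le-u$. This gives
$$\mathbb E(S_L-u)^+\le(\Delta(L)+C)\,\mathbb P(S_L\ge u).$$
Integrating over $u>0$ yields $\mathbb ES_L^2\le2\Delta(L)(\Delta(L)+C)$. ∎

To transfer these properties from points to windows, we need to know how much it costs to reach all the sites of a window.

**Definition 3.2.** A number $Q\ge1$ is an *access cost for width $\ell$* if the following statement and its backward version hold. For every window $I$ of width at most $\ell$, there are an integer $M$, an even site $z$ lying $M$ rows below $I$, and a random variable $\xi\ge0$, such that
$$X^I_t\le Y^z_{M+t}+\xi\ \ \text{ for all }t\ge0,\qquad\mathbb E\xi\le Q,\qquad\Delta(M)\le Q .$$

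**Lemma 3.3.** *Let $\ell\ge4$, and let $\mathcal V\subset[-1,1]$ be an interval of length at least $2\ell/M$. Then*
$$Q=C\Big(\sqrt{M\log M}+M\max_{\mathcal V}|g_\theta|\Big)$$
*is an access cost for width $\ell$. Consequently, if $v$ is a maximizer of $g_\theta$, one can take:*

1. *$Q=C\ell$ in all cases;*
2. *$Q=o(\ell)$ as $\ell\to\infty$, if $g_\theta(v+u)=o(u)$ as $u\to0$ from at least one side;*
3. *$Q=C\ell^{\sigma}\sqrt{\log\ell}$ with $\sigma=\frac{1+\alpha}{1+2\alpha}$, if $g_\theta(v+u)=O(|u|^{1+\alpha})$.*

*Proof.* Let $I'$ be the set of even sites of the row within distance $1$ of $I$. Modifying the first step of the paths that start at odd sites shows that $X^I_t\le X^{I'}_t+C$. Choose an even site $z$, lying $M$ rows below, such that the directions from $z$ to all the sites of $I'$ belong to $\mathcal V$. Then
$$Y^z_{M+t}\ge X^{I'}_t+\min_{z'\in I'}G_\theta(z,z').$$
Since $M\ge\ell$, the first claim follows from (2.2), (2.3) and (3.1).

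For (1) and (2), let $\mathcal V$ have endpoints $v$ and $v+u$, and let $M=\lceil2\ell/|u|\rceil$. In (1), keep $u$ fixed. In (2), let $\ell\to\infty$ first and then $u\to0$. For (3), take $M=\lceil\ell^{2\sigma}\rceil$ and $u=2\ell/M$, with $\ell$ large. ∎

Let $Q$ be an access cost for width $\ell$, let $I$ be a window of width at most $\ell$, and put $S_L^I=\max_{t\le L}(X^I_t)^-$. Definition 3.2 and Lemma 3.1 give, for every bounded stopping time $\tau$,
$$\mathbb EX^I_\tau\le CQ,\qquad\mathbb ES^I_L\ge\Delta(L)-2Q. \tag{3.3}$$
Since $I$ contains an even site, $S^I_L$ is dominated by a copy of $S_L$. Hence
$$\mathbb E(S^I_L)^2\le C(1+\Delta(L))^2,\qquad\mathbb E(X^I_L)^+\le CQ+\Delta(L). \tag{3.4}$$

The next lemma says that large fluctuations make the passage between *any* two windows unfavourable with positive probability. It requires no control on the transversal wandering of the paths.

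**Lemma 3.4.** *There are constants $A\ge32$ and $q>0$ with the following property. Let $Q$ be an access cost for width $\ell$, and suppose that $\bar\Delta(L)\ge AQ$. Then, for all windows $I,J$ of width at most $\ell$, at times $0$ and $L$,*
$$\mathbb P\big(G_\theta(I,J)\le-\bar\Delta(L)/8\big)\ge q .$$

*Proof.* Write $\bar\Delta=\bar\Delta(L)$. Reversing time if necessary, assume that $\bar\Delta=\Delta(L)$. By (3.3), (3.4) and the Paley–Zygmund inequality,
$$\mathbb P(S_L^I\ge\bar\Delta/4)\ge c .$$

Let $p=\mathbb P(\max_{t\le L}\check X^J_t<\bar\Delta/8)$. Stop $\check X^J$ when it reaches $\bar\Delta/8$, or at time $L$ if it does not. The backward versions of (3.3) and (3.4), with the Cauchy–Schwarz inequality, give
$$CQ\ \ge\ (1-p)\bar\Delta/8-C\sqrt p\,\bar\Delta .$$
If $A$ is large, the left side is at most $\bar\Delta/16$. Therefore $p\ge c$.

Let $\tau$ be the first time when $X^I\le-\bar\Delta/4$. On the event $\{\tau=s\}$ with $s\le L$,
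$$G_\theta(I,J)\le X^I_s+\check X^J_{L-s}.$$
This event depends only on the layers $0,\dots,s-1$. The variable $\check X^J_{L-s}$ depends only on the layers $s,\dots,L-1$, and it is below $\bar\Delta/8$ with probability at least $p$. Summing over $s$ proves the lemma. ∎

## 4 Many lines

Consider the slab $(\mathbb Z/2N\mathbb Z)\times\{0,\dots,L\}$. A *crossing* is a path from its bottom row to its top row. For $b\in\mathbb R$, let
$$\Xi(b)=\sum_{\mathcal A}\prod_{\gamma\in\mathcal A}e^{-b}\,W_\theta(\gamma),$$
where $\mathcal A$ runs over all the families of disjoint crossings, including the empty one. Cut the torus into slabs of height $L$ and forget the matching conditions between them. The leftover layers contribute $O(N)$ to the logarithm, so (2.1) gives
$$f\big(H_c(\theta)+b/L,\theta\big)\le\limsup_{N\to\infty}\frac{\mathbb E\log\Xi(b)}{2NL}. \tag{4.1}$$
We have $\Xi(0)\le\prod_z(1+e^{Y^z_L})$, where $z$ runs over the bottom row. Using (3.1) and letting $L\to\infty$, we find
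$$f(H_c(\theta),\theta)=0. \tag{4.2}$$

By Lemma 2.2 and (P2), for $L\ge2$,
$$\partial_\delta\mathbb E_\delta\log\Xi(b)\ge-c_0L\,\partial_b\mathbb E_\delta\log\Xi(b)$$
for some constant $c_0>0$. Indeed, $-\partial_b\log\Xi$ is the mean number of crossings. Hence
$$\mathbb E\log\Xi(b)\le\mathbb E_\delta\log\Xi(b+c_0\delta L),\qquad\delta\in[0,1]. \tag{4.3}$$

**Lemma 4.1.** *Let $\ell\ge4$, $B\ge1$, $|b|\le B$ and $q\in(0,1)$. Suppose that, for all windows $I,J$ of width at most $\ell$, at times $0$ and $L$,*
$$\mathbb E(X^I_L)^+\le B,\qquad\mathbb P\big(G_\theta(I,J)\le b-1\big)\ge q .$$
*Then, for $N$ large and $0\le\delta\le\min(1,B/L)$,*
$$\mathbb E_\delta\log\Xi(b)\le C_q\,B\,N\big(\ell^{-1}+\delta^2L\big).$$

*Proof.* We first reduce the problem to counting disjoint crossings. Attach independent centred standard Gumbel variables $\zeta_\gamma$ to the crossings and $\zeta_z$ to the sites of the bottom row. Give a crossing $\gamma$ that starts at $z$ the *score*
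$$V(\gamma)=\log W_\theta(\gamma)+\zeta_\gamma-\zeta_z .$$
Let $\mathcal N(u)$ be the largest number of disjoint crossings with score at least $u$.

A family $\mathcal A$ selects, at each bottom site $z$, either a crossing or nothing. We use $\zeta_z$ for the second option. Apply the identity $\log\sum_ae^{h(a)}=\mathbb E^\zeta\max_a[h(a)+\zeta_a]$ at each site in turn, and move the expectations outside the maxima, as in [HJ]. Subtracting the centred variable $\sum_z\zeta_z$, we get
$$\log\Xi(b)\le\mathbb E^\zeta\max_{\mathcal A}\sum_{\gamma\in\mathcal A}(V(\gamma)-b)\le\mathbb E^\zeta\int_b^\infty\mathcal N(u)\,du. \tag{4.4}$$
From here on, probabilities include the variables $\zeta$. Since $\mathbb P(\zeta_\gamma-\zeta_z\ge r)\le e^{-r}$, every set $\mathcal S$ of crossings satisfies
$$\mathbb P\big(\exists\gamma\in\mathcal S:V(\gamma)\ge u\ \big|\ w\big)\le\min\big(1,e^{-u}W_\theta(\mathcal S)\big). \tag{4.5}$$

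The scores of disjoint crossings involve disjoint sets of independent variables. Each variable acts monotonically, and in the same sense, on all the scores. The BK inequality [BK] therefore gives, for sets of crossings $\mathcal S_1,\dots,\mathcal S_k$,
$$\mathbb P_\delta\big(\exists\text{ disjoint }\gamma_i\in\mathcal S_i\text{ with all }V(\gamma_i)\ge u\big)\le\prod_{i=1}^k\mathbb P_\delta\big(\exists\gamma\in\mathcal S_i:V(\gamma)\ge u\big). \tag{4.6}$$
The usual proof applies to real-valued variables. Give each index $i$ its own copy of the variables, one variable at a time. Given all the others, the event says that this variable lies in the union of $k$ nested half-lines, one for each index. Using independent copies cannot decrease its probability.

Now divide the bottom row, and likewise the top row, into $m\le4N/\ell$ windows of width at most $\ell$.

*High scores.* By Lemma 2.2, $\mathbb E_\delta(X^I_L)^+\le B+C\delta L\le CB$. Let $p_I(u)$ be the $\mathbb P_\delta$-probability that some crossing from $I$ has score at least $u$. By (4.5),
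$$\int_0^\infty p_I(u)\,du\le\mathbb E_\delta(X^I_L)^++1\le CB .$$
Since $p_I$ is non-increasing, there is a constant $C_1\ge1$ such that $p_I(u)\le1/2$ for $u\ge C_1B$. For such $u$, (4.6) shows that the largest number of disjoint crossings from $I$ with score at least $u$ has mean at most $\sum_{k\ge1}p_I(u)^k\le2p_I(u)$. Summing over the windows,
$$\mathbb E_\delta\int_{C_1B}^\infty\mathcal N(u)\,du\le CBm. \tag{4.7}$$

*Low scores.* We first work under $\mathbb P$. By (4.5) and the hypothesis, the probability that some crossing from $I$ to $J$ has score at least $b$ is at most $1-q(1-e^{-1})\le1-q/2$.

Disjoint crossings keep their cyclic order. For $k$ disjoint crossings, the list of pairs (initial window, final window) is therefore determined by three pieces of data: the number of starting points in each window, the number of endpoints in each window, and one of $k$ cyclic shifts. By (4.6),
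$$\mathbb P(\mathcal N(b)\ge k)\le k\binom{k+m}{m}^2(1-q/2)^k .$$
Use $\binom{k+m}m\le r^{-m}(1-r)^{-k}$ with $r=q/8$. It follows that $\mathbb Ee^{c_q\mathcal N(b)}\le e^{C_qm}$ for some $c_q>0$.

The relative entropy of $\mathbb P_\delta$ with respect to $\mathbb P$, restricted to the slab, is at most $C\delta^2NL$. The entropy inequality then gives
$$\mathbb E_\delta\mathcal N(b)\le C_q(m+\delta^2NL). \tag{4.8}$$

Finally, $\int_b^{C_1B}\mathcal N(u)\,du\le(C_1+1)B\,\mathcal N(b)$. The lemma follows from (4.4), (4.7) and (4.8). ∎

We can now prove the smoothing inequality.

**Proposition 4.2.** *There are constants $C,\varepsilon_0>0$ such that, for every $\ell\ge4$, every access cost $Q$ for width $\ell$, and every $\varepsilon\in(0,\varepsilon_0]$,*
$$\varphi(\varepsilon)\le C\varepsilon\big(\ell^{-1}+\varepsilon Q\big).$$
*If $\bar\Delta(\lceil Q/\varepsilon\rceil)\ge AQ$, the term $\varepsilon Q$ can be omitted.*

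*Proof.* Put $L_0=\lceil Q/\varepsilon\rceil$, so that $L_0\le2Q/\varepsilon$.

*Case 1: $\bar\Delta(L_0)\ge AQ$.* Let $L\le L_0$ be the first integer with $\bar\Delta(L)\ge AQ$. By Lemma 3.4 and (3.4), Lemma 4.1 applies with
$$b=1-\bar\Delta(L)/8\le-\bar\Delta(L)/16,\qquad B=C\bar\Delta(L),\qquad\delta=0 .$$
Put $\varepsilon'=|b|/L$. Then (4.1) gives
$$\varphi(\varepsilon')\le C\bar\Delta(L)/(\ell L)\le C\varepsilon'/\ell .$$
Moreover $\varepsilon'\ge AQ/(16L_0)\ge\varepsilon$. The function $\varphi$ is convex and $\varphi(0)=0$ by (4.2). Hence $\varphi(\varepsilon)\le C\varepsilon/\ell$.

*Case 2: $\bar\Delta(L_0)<AQ$.* Take $L=L_0$. By (3.4), $\mathbb E(X^I_L)^+\le C_2Q$ for some constant $C_2$. Since $G_\theta(I,J)\le X^I_L$, Markov's inequality shows that the second hypothesis of Lemma 4.1 holds with $b=2C_2Q+1$ and $q=1/2$.

Define $\delta$ by $c_0\delta L=b+\varepsilon L$. Then $\delta\le C\varepsilon$, which is at most $1$ if $\varepsilon_0$ is small. Apply (4.3), and then Lemma 4.1 with $B=\max(b,\delta L)\le CQ$:
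$$\mathbb E\log\Xi(-\varepsilon L)\le\mathbb E_\delta\log\Xi(b)\le CQN\big(\ell^{-1}+\varepsilon^2L\big).$$
Dividing by $2NL$ and using (4.1) concludes the proof. ∎

**Remark 4.3.** The KPZ scaling expected for a single line says that $C\sqrt\ell$ is an access cost for width $\ell$, and that $\bar\Delta(L)\ge cL^{1/3}$. Under these two hypotheses, Case 1 occurs with $\ell$ a small multiple of $1/\varepsilon$. Proposition 4.2 then gives $\varphi(\varepsilon)\le C\varepsilon^2$, as predicted in [KN]. We do not prove or use these hypotheses.

## 5 The shape function has no corners

With the trivial access cost $Q=C\ell$, Proposition 4.2 only gives $\varphi(\varepsilon)\le C\varepsilon^{3/2}$. To improve on this at every point, we need the following.

**Proposition 5.1.** *The function $g$ is differentiable on $(-1,1)$.*

The idea is that a corner would make transversal motion so expensive that widening a tube would not help a line confined to it.

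*Proof.* Suppose that $g$ has a corner at $v\in(-1,1)$. Put
$$\theta_\pm=-g'(v\pm),\qquad\theta=\frac{\theta_++\theta_-}2,\qquad\kappa=\frac{\theta_+-\theta_-}2>0 .$$
Then $v$ maximizes $g_\theta$, $g_{\theta_+}$ and $g_{\theta_-}$, and
$$W_{\theta_\pm}(\gamma)=W_\theta(\gamma)\,e^{\pm\kappa d(\gamma)},\qquad d(\gamma):=x(\gamma)-v\,t(\gamma). \tag{5.1}$$
By Lemma 3.3(2), at $\theta_+$ and at $\theta_-$ there is an access cost $o(\ell)$.

A *tube* of radius $R$ is a set $\{(x,t):|x-vt-a|\le R\}$. We call $a$ its *offset*, and we call the tube *standard* if $a=0$. Below, $R$ is a large integer. By (P2), disjoint tubes depend on independent weights.

Let $U^R_t$ be the logarithm of the $W_\theta$-weight of the paths in the standard tube from time $0$ to time $t$. We say that the tube *collapses by time $t$* if $\min_{s\le t}U^R_s\le-\kappa R$. We use the same expression for its translates by even sites, counting time from the image of the origin.

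Fix $n=10^9$ and $p=n^{-3}$. Let $T^+(R)$ be the first time by which the probability of collapse is at least $1-p$. Let $T^-(R)$ be its backward analogue, and put $T(R)=\min(T^+(R),T^-(R))$. We will show that, for large $R$,
$$R^{9/8}\le T(R)\le R^{12},\qquad T(nR)\le10\,n\,T(R). \tag{5.2}$$
These bounds are contradictory. Iterating the last one gives $(n^kR)^{9/8}\le(10n)^kT(R)$ for all $k$, whereas $n^{1/8}>10$.

*Step 1: the a priori bounds.* The argument is the same in both time directions.

Let $t=\lceil\sqrt R\rceil$, and choose even sites $z_j$ at times $jt$ within distance $1$ of the line $x=vs$. All paths of duration at most $t$ from $z_j$ stay in the standard tube. By (2.2) and (2.3), with probability tending to one, $G_\theta(z_j,z_{j+1})\ge-C\sqrt{t\log t}$ for all $j\le R^{5/8}$. On this event, $U^R_s\ge-CR^{7/8}\sqrt{\log R}$ for all $s\le R^{9/8}$. This proves the lower bound.

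For the upper bound, let $t=R^6$. Let $U$ be the logarithm of the $W_\theta$-weight of the paths in any tube of radius $R$, between two rows at distance $t$. By Lemma 2.2 and (P2),
$$\sum_e{\rm Cov}(\omega_e,U)\ge ct,$$
where the sum has at most $CRt$ terms. As in [NP], the Cauchy–Schwarz inequality gives ${\rm Var}\,U\ge ct/R$. By (2.2), $\mathbb E|U-\mathbb EU|^4\le Ct^2$. Hölder's inequality then gives
$$\mathbb E|U-\mathbb EU|\ge c\,(t/R)^{3/2}/t=cR^{3/2}.$$
Let $U'$ be the independent copy of $U$ obtained by a horizontal translation by $2R+2$. Both variables are bounded by $X^I_t$, for a window $I$ of width at most $5R$. By (3.3) and Lemma 3.3(1),
$$\mathbb EU+cR^{3/2}\le\mathbb E\max(U,U')\le CR .$$
So $\mathbb EU\le-R$ for large $R$. Cutting the time interval $[0,R^{12}]$ into $R^6$ pieces, we get $\mathbb EU^R_{R^{12}}\le-R^7$. By (2.2), the tube collapses by time $R^{12}$ with probability tending to one.

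*Step 2: upward fluctuations are rare.* Write $T=T(R)$ and fix $\eta>0$. We claim that the following holds for large $R$, for every tube $\mathcal B$ of radius $nR$, every time $t_0$, and either sign. With probability at least $1-\eta$,
$$W_{\theta_\pm}\big(\text{paths in }\mathcal B\text{ from time }t_0\text{ to time }t_0+s\big)\le e^{\kappa R/8}\quad\text{for all }s\le T. \tag{5.3}$$
The same holds for the paths from time $t_0-s$ to time $t_0$, with the same proof.

Suppose not, and translate so that $t_0=0$. Choose $k$ such that $(1-\eta)^k+(1-p)^k\le1/100$. Take $k$ disjoint horizontal translates of $\mathcal B$, and $k$ disjoint horizontal translates of the standard tube of radius $R$, all by even sites. We can arrange that their sections at time $0$ lie in one window $I$ of width at most $CknR$.

With probability at least $0.99$, one translate of $\mathcal B$ violates (5.3), and one of the thin tubes does not collapse by time $T-1$. Let $X^I$ be the window process at $\theta_\pm$. On this event, $X^I$ exceeds $\kappa R/8$ at some time $s\le T$. It also stays above $-3\kappa R-C$ until time $T$, by (5.1) and because $|d|\le2R$ in a thin tube.

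Let $\tau$ be the minimum of $T$ and the exit time of $X^I$ from $(-4\kappa R,\kappa R/8]$. Then
$$\mathbb EX^I_\tau\ge0.99\,\kappa R/8-0.01\cdot5\kappa R\ge\kappa R/16 .$$
But (3.3) and the access cost at $\theta_\pm$ give $\mathbb EX^I_\tau\le o(R)$. This contradiction proves the claim.

*Step 3: the recursion.* Reversing time if necessary, assume that $T=T^+(R)$. Let $\mathcal B$ be the standard tube of radius $nR$, and take $\eta=p/(80n)$. Consider the $10n$ time intervals $[jT,(j+1)T]$ with $0\le j<10n$.

Let $\mathcal E$ be the event that, in each interval and for both signs, (5.3) holds forwards from its beginning and backwards from its end. Then $\mathbb P(\mathcal E)\ge1-p/2$.

Let $\mathcal Z_j$ be the $W_\theta$-weight of the paths in $\mathcal B$ that cross the $j$-th interval. By (5.1), $W_\theta\le\frac12(W_{\theta_+}+W_{\theta_-})$. So on $\mathcal E$ we have $\mathcal Z_j\le e^{\kappa R/8}$. The same bound holds for the paths in $\mathcal B$ from any intermediate time to $(j+1)T$.

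We now show that $\mathcal Z_j$ is usually much smaller. There are two kinds of paths.

First, consider the paths that have an initial portion with $|d|\ge R/2$. On $\mathcal E$, by (5.1) and (5.3), the portions of a given duration with this property have total $W_\theta$-weight at most $2e^{-\kappa R/2+\kappa R/8}$. These paths therefore contribute at most $2Te^{-\kappa R/4}$ to $\mathcal Z_j$.

Second, choose at most $5n$ translates of the standard tube of radius $R$, by even sites at time $jT$, such that every point of $[-nR,nR]$ is within $R/2$ of one of their offsets. Every remaining path stays in one of these tubes. Call the interval *good* if all of them collapse within it. Split the paths at the collapse time. On $\mathcal E$ and in a good interval, they contribute at most $5n\,e^{-\kappa R+\kappa R/8}$.

Since $T\le R^{12}$, we conclude that $\mathcal Z_j\le e^{-\kappa R/8}$ on $\mathcal E$ in every good interval, provided $R$ is large.

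The intervals are independent, and each fails to be good with probability at most $5np$. So at least four of them fail with probability at most $(50/n)^4\le p/2$. Hence, with probability at least $1-p$,
$$U^{nR}_{10nT}\le\sum_j\log\mathcal Z_j\le-(10n-6)\,\kappa R/8\le-\kappa nR .$$
Thus $T^+(nR)\le10nT$, which completes the proof of (5.2). ∎

## 6 Proof of the main results

### 6.1 Proof of Theorem 1.2

Let $\theta=H_2$. The function $g_\theta$ has a maximizer in $(-1,1)$, and it is differentiable there by Proposition 5.1. So Lemma 3.3(2) provides an access cost $Q(\ell)=o(\ell)$. Apply Proposition 4.2 with $\ell=\lceil K\varepsilon^{-1/2}\rceil$, for a fixed $K$. This gives
$$\limsup_{\varepsilon\searrow0}\varepsilon^{-3/2}\varphi(\varepsilon)\le C/K .$$
Since $K$ is arbitrary, the theorem follows. ∎

### 6.2 Proof of Theorem 1.3

Use Lemma 3.3(3) and Proposition 4.2, with $\ell=\lceil\varepsilon^{-1/(1+\sigma)}\rceil$. We obtain
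$$\varphi(\varepsilon)\le C\varepsilon^{1+\frac1{1+\sigma}}\sqrt{\log(1/\varepsilon)},\qquad 1+\frac1{1+\sigma}=\frac32+\frac\alpha{4+6\alpha}.$$

Let $\nu=-g''$, a locally finite measure on $(-1,1)$. Condition (1.2) holds at $v$ whenever $\nu([v-u,v+u])=O(u^\alpha)$. By the density theorem for Hausdorff measures [Ma, Ch. 6], the set where this fails has zero $\alpha$-dimensional Hausdorff measure. Taking $\alpha=1$, and then letting $\alpha\searrow0$, proves the remaining statements. ∎

### 6.3 Proof of Theorem 1.4

Let $\theta=H_2$, and let $v$ be a maximizer of $g_\theta$. Put $t=\lceil K\varepsilon^{-2}\log(1/\varepsilon)\rceil$, with $K$ a large constant. Let $z$ be an even site at time $t$ within distance $1$ of the line $x=vs$. Let $G^R$ be the logarithm of the $W_\theta$-weight of the paths from $0$ to $z$ that stay within horizontal distance $R$ of this line. We claim that
$$\mathbb EG^R\ge-C\sqrt{t\log t}\ge-\varepsilon t/2 \tag{6.1}$$
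holds with $R=2t$ for every $\theta$, and with $R=Ct^{3/4}(\log t)^{1/4}$ for almost every $\theta$.

If $R=2t$, the restriction is void, and (6.1) follows from (2.3).

For almost every $\theta$, the convex function $H_c$ is twice differentiable at $\theta$. By convex duality, $g_\theta(v+u)\le-cu^2$ in that case. Let $z'$ be a site at distance more than $R$ from the line, at an intermediate time. Lemma 2.1 gives
$$\mathbb E[G_\theta(0,z')+G_\theta(z',z)]\le C-cR^2/t .$$
Choose the constant in $R$ large. By (2.2) and a union bound, with probability at least $1-1/t$, the paths through such sites carry at most half of the total weight. Since $G^R\ge-Ct$ in all cases, (6.1) follows.

On $\mathbb T_N$, start $k=\lfloor N/(2R)\rfloor$ lines from the sites $(x_i,0)$, where $x_i=2\lfloor iN/k\rfloor$. Let each line make $\lfloor2N/t\rfloor-C$ successive displacements equal to $z$, each confined as in the definition of $G^R$. These lines are disjoint. In the remaining layers, join line $i$ to the starting point $x_{i+j}$, with one suitable $j$ for all $i$. This can be done with deterministic, almost parallel paths, at a total cost $O(N)$ in the logarithm.

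At $H_1=H_c(\theta)-\varepsilon$, each displacement contributes at least $\varepsilon t/2$ in expectation, by (6.1). So (2.1) gives $\varphi(\varepsilon)\ge c\,\varepsilon/R$, even with $\liminf$ in place of $\limsup$ in the definition of $F$. Inserting the two values of $R$ proves the theorem. ∎

### 6.4 Proof of Proposition 1.1

By (2.1), $f$ is non-negative and non-increasing in $H_1$. It vanishes at $H_1=H_c(H_2)$ by (4.2), and it is positive for smaller $H_1$ by Theorem 1.4. The function $g$ is concave and differentiable, hence continuously differentiable. Its slopes at $\pm1$ are infinite by Lemma 2.1, so $g'$ maps $(-1,1)$ onto $\mathbb R$. ∎
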